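\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Dc}{\mathscr{D}}
\newcommand{\Jc}{\mathscr{J}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\PSL}{{\rm PSL}}

\title{Entropy and dimension for analytic foliated circle bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the dimension of the harmonic measure of a real analytic foliated circle bundle without invariant transverse measure. Transversally, it is $\min(1,h/\chi)$, where $h$ is the Kaimanovich entropy of the leaves and $-\chi$ is the Lyapounov exponent. This follows from the same formula for random walks on groups of analytic circle diffeomorphisms, which we prove with no discreteness, separation or Diophantine hypothesis. Furstenberg measures for $\PSL_2(\R)$ are a special case.
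\end{abstract}

\noindent
{\bf Classification AMS 2020:} 37C85, 37A35, 28A80, 60B15.

\bigskip
\noindent
{\bf Notation.} The circle is $\T=\R/\Z$, and $B(x,r)$ is the arc of center $x$ and radius $r$. Derivatives are written $Dg$, never with a prime. A map $g$ has distortion at most $2$ on $B(x,r)$ if $1/2\leq Dg/Dg(x)\leq 2$ there. The dyadic arc of length $2^{-\lfloor k\rfloor}$ containing $x$ is $\Dc_k(x)$. It is $\T$ when $k\leq 0$, and $\Dc_k$ acts on tuples coordinatewise. Shannon entropy and mutual information are $H$ and $I$. Logarithms are in base 2, except in Section \ref{s:fol}. ``With high probability'' means with probability tending to 1.

\section{Introduction}

The purpose of this paper is to compute the dimension of a harmonic measure from the entropy of the leaves when the holonomy is not assumed to be discrete. We treat foliated circle bundles which are transversally real analytic, together with the random walks on their holonomy groups.

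Dinh, Nguy\^en and Sibony \cite{DNS} defined a hyperbolic entropy for Riemann surface laminations, and local entropies for their harmonic measures. These numbers record how fast nearby leaves separate. The entropy $h_K$ of Kaimanovich \cite{Kai88}, on the other hand, is computed from the heat kernel of a single leaf. At the end of \cite{DNS}, the authors ask how the two notions are related and how $h_K$ reflects the transverse dynamics.

For an analytic foliated circle bundle without invariant transverse measure, we show that the transverse part $\mu$ of the harmonic measure satisfies
$$\dim\mu=\min\Big(1,{h_K\over\chi}\Big),$$
where $\chi>0$ is the rate of contraction of the holonomy along Brownian paths, see Theorem \ref{t:fol}. Our main result, Theorem \ref{t:main}, is the same formula for a random walk on a finitely generated group of analytic circle diffeomorphisms, with the asymptotic entropy $h$ of the walk in place of $h_K$. It implies that the circle, up to a canonical quotient, is the Poisson boundary of the walk exactly when $h\leq\chi$.

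Such formulas begin with Ledrappier \cite{Led}, who expressed the dimension for $\PSL_2$ as $h_F/\chi$. The Furstenberg entropy $h_F$ is defined in terms of the unknown measure, whereas $h$ depends only on the walk on the abstract group. The equality $h_F=h$ is known under discreteness hypotheses, see Ledrappier \cite{Led}, Deroin \cite{Der} and He-Jiao-Xu \cite{HJX}. See also Deroin-Dupont-Kleptsyn \cite{DDK} for holomorphic foliations.

In a non-discrete group, distinct long words can be extremely close, and one has to prove that this does not lower the dimension. This is the analogue of the exact overlaps conjecture for self-similar measures. After the work of Hochman \cite{Hoc}, the formula was proved for $\PSL_2(\R)$ by Hochman-Solomyak \cite{HS} and for analytic contractions of an interval by Rapaport \cite{Rap}. Both assume that distinct words are exponentially separated. Varj\'u \cite{Var} removed this assumption for Bernoulli convolutions by arithmetic methods. To our knowledge, Theorem \ref{t:main} is new even for finitely supported measures on $\PSL_2(\R)$. Self-similar measures come from groups with a fixed point, and we make no claim about them.

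The proof has two parts. In Section \ref{s:small}, we show that if $\dim\mu<1$, a random word has little entropy below its scale of contraction, uniformly in its length. This is a uniform version of Hochman's principle of entropy increase. We prove it by adding many independent displacements of the same size, produced in different parts of the word. This idea is taken from the variance summation method of Kittle-Kogler \cite{KK}.

Section \ref{s:two} contains the argument which replaces separation. We draw two very close words which share every other block. At the two ends of a shared block, their discrepancy can be computed from the left and also from the right, so it is almost independent of that block. But a long random block cannot conjugate one non-trivial analytic map to another unless one of the two contains information about it. Hence the discrepancy is the identity most of the time, and approximate relations are exact ones.

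In Section \ref{s:fol}, we return to foliations, compare $h_K$ with the entropies of \cite{DNS} and state two problems.

\section{Random walks on the circle}\label{s:walk}

In this section, we state the main theorem and prepare its proof. The lemmas given here use only standard arguments.

Let $\Gamma$ be a finitely generated group of orientation preserving real analytic diffeomorphisms of $\T$ which preserves no probability measure. Let $|g|$ denote the word length. Let $\nu$ be a probability measure on $\Gamma$ with $\sum|g|\nu(g)<\infty$. In particular, $\nu$ has finite entropy. We assume that its support generates $\Gamma$ as a semigroup. When $\Gamma\subset\PSL_2(\R)$, it is enough that it generates $\Gamma$ as a group. The law $\check\nu$ of $g^{-1}$ satisfies the same hypotheses.

Let $(g_i)_{i\in\Z}$ be independent with law $\nu$. Put
$$g_{a,t}:=g_{a+1}\circ\cdots\circ g_t,\qquad W_t:=g_{0,t},\qquad h:=\lim_{n\to\infty}{H(W_n)\over n}=\inf_n{H(W_n)\over n}\cdot$$
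We will use the following classical facts.
\begin{enumerate}
\item[(F1)] There is a unique probability measure $\mu$ with $\mu=\sum\nu(g)g_*\mu$, and it has no atom \cite[Section 5]{DKN}, \cite{Fur}. The number $\chi:=-\sum\nu(g)\int\log Dg\,d\mu$ is positive \cite{Bax}.
\item[(F2)] There are an integer $d\geq1$ and a continuous monotone map $\pi:\T\to\T$ of degree $d$, the same for $\nu$ and $\check\nu$, which semi-conjugates the action to one where $(W_n)_*\pi_*\mu$ converges almost surely to a Dirac mass. For $\Gamma\subset\PSL_2(\R)$, we take $\pi={\rm id}$ \cite{Fur}. In the other cases, the support of $\mu$ is the unique minimal set. The map $\pi$ collapses its gaps and then divides by a cyclic group of order $d$ commuting with the action \cite[Section 5.2]{Ghy}, \cite[Section 5]{DKN}.
\end{enumerate}

\begin{theorem}\label{t:main}
Let $\Gamma$ and $\nu$ be as above. Then, for $\mu$-almost every $x$,
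$$\lim_{r\to0}{\log\mu(B(x,r))\over\log r}=\min\Big(1,{h\over\chi}\Big).$$
Moreover, $(\T,\pi_*\mu)$ is the Poisson boundary of $(\Gamma,\nu)$ if and only if $h\leq\chi$.
\end{theorem}

The proof will be completed in Section \ref{s:two}. By uniqueness, the cyclic group in (F2) preserves the image of $\mu$. So almost every fiber of $\pi$ consists of $d$ points which cut $\T$ into arcs of $\mu$-measure $1/d$.

Apply (F2) to $g_{t+1},g_{t+2},\ldots$ and take the fiber over the limit point. We get $d$ {\it attracting points} $\x_t=(x_t^1,\ldots,x_t^d)$. We number them cyclically, with a uniformly chosen first point, in such a way that $x_a^l=g_{a,t}(x_t^l)$. Each $x_t^l$ has law $\mu$ and is independent of $(g_i)_{i\leq t}$. The process $(g_t,\x_t)$ is stationary, and it is ergodic because $\mu$ is unique.

In the same way, $g_t^{-1},g_{t-1}^{-1},\ldots$ give a set $E_t$ of $d$ {\it repelling points}, with $E_a=g_{a,t}(E_t)$. Almost surely, each component of $\T\setminus E_t$ contains exactly one $x_t^l$. We call this component $J_t^l$. Reversing time exchanges $\nu$ with $\check\nu$ and $\x_t$ with $E_t$. We write $\check\mu,\check\chi$ for the objects associated with $\check\nu$.

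\begin{lemma}\label{l:chart}
The following properties hold almost surely.
\begin{enumerate}
\item[(i)] There is a stationary sequence $0<r_t\leq1/4$ such that every $g_{a,t}$ extends holomorphically to the disc of center $x_t^l$ and radius $r_t$, with $|D^2g_{a,t}/Dg_{a,t}|\leq1/(2r_t)$ there. In particular, its distortion on $B(x_t^l,r_t)$ is at most $2$.
\item[(ii)] As $a\to-\infty$, the maps $(g_{a,t}-x_a^l)/Dg_{a,t}(x_t^l)$ converge, locally uniformly with all derivatives, to an analytic diffeomorphism $\phi_t^l$ from $J_t^l$ onto $\R$.
\end{enumerate}
\end{lemma}
\proof
(i) There is $C_0>1$ such that each $g\in\Gamma$ extends to the complex neighbourhood of $\T$ of width $C_0^{-|g|}$, with $|D^2g/Dg|\leq C_0^{|g|}$. We have $|g_a|=o(|a|)$. By Birkhoff's theorem, the sum
\begin{equation}\label{e:sum}
\Sigma_t:=\sum_l\sum_{a\leq t}C_0^{|g_a|}Dg_{a,t}(x_t^l)
\end{equation}
is finite. Take $r_t:=1/(4\Sigma_t)$ and argue by descending induction on $a$. If $|Dg_{b,t}|\leq2Dg_{b,t}(x_t^l)$ on the disc for $a\leq b\leq t$, then $g_{a-1,t}$ is defined there. The chain rule gives $|D^2g_{a-1,t}/Dg_{a-1,t}|\leq2\Sigma_t$, which implies the bound for $b=a-1$.

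(ii) On the above disc, the normalized maps converge, because the logarithms of their derivatives are partial sums of a normally convergent series. Let $J\subset J_t^l$ be a closed arc containing $x_t^l$. To get convergence near $J$, it is enough to find one $a$ with $g_{a,t}(J)\subset B(x_a^l,r_a/2)$.

By (F2) for $\check\nu$, we have $\check\mu(g_{a,t}(J))\to0$. In the M\"obius case, the length of this arc also tends to 0, and we conclude by recurrence. In the other cases, $\mu$ and $\check\mu$ have the same support and $x_a^l$ is not the end of a gap. So both halves of $B(x_a^l,r_a/2)$ have positive $\check\mu$-measure, and recurrence applies again.

Finally, the image of $\phi_t^l$ is the image of $\phi_a^l$ dilated by $1/Dg_{a,t}(x_t^l)$. This factor tends to infinity. By stationarity, the image is $\R$.
\endproof

Define $h_F:=\E\log\big({d(g_1)_*\mu\over d\mu}(x_0^1)\big)$ and $\alpha:=h_F/\chi$. These numbers are positive since $\mu$ is not invariant. The next lemma is of Ledrappier's type, see also \cite{HJX}.

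\begin{lemma}\label{l:dim}
The local dimension of $\mu$ exists and equals $\alpha$ almost everywhere.
\end{lemma}
\proof
Put $B_t:=B(x_t^1,r_t)$ and $F_t:=\log[(g_1)_*\mu(W_tB_t)/\mu(W_tB_t)]$. The arcs $W_tB_t$ shrink to $x_0^1$, so $F_t$ converges almost surely to the integrand defining $h_F$. We have $F_t\leq-\log\nu(g_1)$. The covering lemma for intervals gives $\P(\inf F_t<-u)\leq2^{1-u}$. So $\sup|F_t|$ is integrable. If $\theta$ is the shift, Maker's ergodic theorem \cite{Mak} yields
$${1\over T}\log{\mu(B_T)\over\mu(W_TB_T)}={1\over T}\sum_{t=0}^{T-1}F_{T-t}\circ\theta^t\longrightarrow h_F.$$
The times $T$ at which $r_T$ and $\mu(B_T)$ exceed a small constant have a positive density. At these times, $W_TB_T$ lies between two arcs centered at $x_0^1$ with radii $2^{-\chi T+o(T)}$. The lemma follows.
\endproof

Two elementary bounds will be used repeatedly. An integer valued variable $K$ satisfies $H(K)\leq2\E\log(1+|K|)+2$. Next, suppose that $Z$ takes at most $2^k$ values given $Z_0$, and at most $C$ values given $Z_0$ and an event $G$. Then
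\begin{equation}\label{e:fano}
H(Z|Z_0)\leq1+\log C+k\,\P(G^c).
\end{equation}

\begin{lemma}\label{l:ent}
We have $H(\Dc_k(\x_0))=\alpha k+o(k)$ and $H(\Dc_{\chi n}(\x_0)|W_n)=o(n)$. Hence $I(W_n;\Dc_{\chi n}(\x_0))=h_Fn+o(n)$ and $h_F\leq h$.
\end{lemma}
\proof
The lower bound in the first formula follows from Lemma \ref{l:dim} and Fatou's lemma. With high probability, each $x_0^l$ lies in one of $2^{\alpha k+o(k)}$ fixed dyadic arcs. In the variable $\mu([0,x_0^1])$, each of these conditions defines an interval. These intervals cut the circle into at most $2d\cdot2^{\alpha k+o(k)}$ pieces, and (\ref{e:fano}) gives the upper bound.

By Lemma \ref{l:chart}, with high probability $W_n$ and $\Dc_{\log n}(\x_n)$ locate $\x_0$ within $2^{-\chi n+o(n)}$. This gives the second formula.
\endproof

\begin{lemma}\label{l:U}
There is $c_0>0$ with the following property. For large $n$, a random element $s$ with the law of $W_n$ can be coupled with two sets $U^\pm$, each a union of at most $d$ arcs, so that
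\begin{enumerate}
\item[(i)] $s(\T\setminus U^-)\subset U^+$ with high probability;
\item[(ii)] $\P(y\in U^\pm)\leq2^{-c_0n}$ for every $y\in\T$.
\end{enumerate}
\end{lemma}
\proof
Take $s=W_n$, $t=\lfloor n/2\rfloor$ and $r=2^{-n\min(\chi,\check\chi)/3}$. Let $U^+$ and $U^-$ be the $r$-neighbourhoods of $\x_0$ and $E_n$. Let $V$ be a neighbourhood of $E_t$ whose radius tends to 0 slowly. Lemma \ref{l:chart}, in both directions of time, shows that with high probability $g_{0,t}(\T\setminus V)\subset U^+$ and $g_{t,n}^{-1}(V)\subset U^-$. This gives (i).

Now replace $U^+$ by the empty set unless $\mu(B(x_0^l,2r))\leq2^{-c_0n}/d$ for all $l$, and treat $U^-$ in the same way with $\check\mu$. Then (ii) holds. By Lemma \ref{l:dim}, property (i) survives if $c_0$ is small.
\endproof

When $s$ is coupled with other variables, we draw $U^\pm$ independently of them given $s$. For any random point $y$, the event $y\in U^\pm$ has probability at most $2^{-c_0n}$ under the product of the laws of $y$ and $U^\pm$. The data processing inequality then gives
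\begin{equation}\label{e:U}
\P(y\in U^\pm)\leq{I(s;y)+1\over c_0n}\cdot
\end{equation}

\section{Entropy at small scales}\label{s:small}

We now look at a random word below its own scale of contraction. For $g\in\Gamma$ and $y\in\T$, put
$$\sigma(g,y):=\lfloor-\log Dg(y)\rfloor\quad\mbox{and}\quad L_k(g,y):=\big(\sigma(g,y),\,\Dc_{\sigma(g,y)+k}(g(y))\big).$$
In this section, $y$ has law $\mu$ and is independent of $W_t$, and $L_k$ stands for $L_k(W_t,y)$. The uniformity in $t$ in the next statement is essential.

\begin{proposition}\label{p:small}
If $\alpha<1$, then $\sup_tH(L_k|L_0,y)=o(k)$.
\end{proposition}

Assume that the conclusion fails. We will show that $\alpha=1$. We use the same letter for a word and for its product.

\begin{lemma}\label{l:pair}
There are constants $c,q>0$, integers $k_i\uparrow\infty$ and $t_i$, and sets $G_i$ with $\mu(G_i)\geq c$, with the following property. For $y\in G_i$, there is an exchangeable pair $(w,w')$ of words, each of law $\nu^{\otimes t_i}$, and a symmetric event of probability at least $c$, called success, on which
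\begin{enumerate}
\item[(i)] $2^{-k_i-q}\leq|w'(y)-w(y)|/Dw(y)\leq2^{1-k_i}$;
\item[(ii)] $|\log Dw'(y)-\log Dw(y)|\leq1/k_i$;
\item[(iii)] $|D^2w/Dw|$ and $|D^2w'/Dw'|$ are at most $k_i$ on $B(y,1/k_i)$.
\end{enumerate}
\end{lemma}
\proof
For some $b>0$, there are arbitrarily large $k$ such that $H(L_k|L_0,y)\geq4bk$ for some $t$. Conditioning also on $\tau:=\lfloor k\log DW_t(y)\rfloor$ costs at most $\log(k+1)$. The first $\lceil bk\rceil$ digits carry at most $bk+1$ bits. Fix an integer $q\geq3/b$ and cut the other digits into groups of $q$. We find $bk\leq j\leq k$ with
$$H(L_{j+q}|L_j,\tau,y)\geq2bq.$$

Draw two words $w,w'$ independently given $(L_j,\tau,y)$. Let $p$ be the probability that their arcs of order $\sigma+j+q$ are neither equal nor adjacent. By (\ref{e:fano}), $2bq\leq1+\log3+qp$, so $p\geq b$. On this event, (i) and (ii) hold with $k_i=j$. By Lemma \ref{l:chart}, (iii) holds with high probability, uniformly in $t$. So success has probability at least $b/2$. Take $c=b/4$, and let $G_i$ be the set where its conditional probability given $y$ is at least $c$.
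\endproof

Consider the Markov chain $y_t:=x^1_{-t}$, whose successive steps are $g_0,g_{-1},\ldots$ Put $D_t:=Dg_{-t,0}(y_0)$ and $\kappa_t:=-\log D_t$. We extend $\kappa_t$ to $t<0$ as an additive cocycle.

\begin{lemma}\label{l:hit}
Almost surely, there is $C$ such that for infinitely many $i$ one can find $t$ with $y_t\in G_i$ and $|\kappa_t-k_i|\leq C$.
\end{lemma}
\proof
The event is invariant under the shift, so we only need that it has positive probability. Let $\Omega$ be the probability space. The map $(\omega,a)\mapsto(\theta^{-1}\omega,a+\kappa_1(\omega))$ preserves $\P\otimes da$ on $\Omega\times\R$. Since $\kappa_t/t\to\chi$, the set
$$F:=\{a\geq0\ \mbox{ and }\ a+\kappa_t<0\mbox{ for all }t<0\}$$
is a fundamental domain. Its measure is at most $\E|\kappa_1|<\infty$.

Choose $K$ so that $\Omega_K:=\{\#\{t:|\kappa_t|\leq1\}\leq K\}$ has probability at least $1-c/2$. The set $(\Omega_K\cap\{y_0\in G_i\})\times[k_i,k_i+1]$ has measure at least $c/2$ and meets each orbit at most $K$ times. So its saturation meets $F$ in measure at least $c/(2K)$. Hence a subset of $F$ of positive measure lies in infinitely many of these saturations.
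\endproof

\noindent
{\bf End of the proof of Proposition \ref{p:small}.}
Fix $\eta>0$. Choose a constant $C$ which works in Lemma \ref{l:hit} with probability at least $1-\eta$. Then fix a large integer $M$ and, after it, a large index $i_0$.

We generate the chain as follows. Whenever $y_t\in G_i$ and $|\kappa_t-k_i|\leq C$ for some $i\geq i_0$, we take the least such $i$, draw a pair $(w,w')$ as in Lemma \ref{l:pair}, and use $w$ for the next $t_i$ steps. Otherwise, we make one step with law $\nu$. The steps are still independent with law $\nu$. With probability at least $1-\eta$, there are infinitely many trials, hence infinitely many successes.

For $\xi\in\{0,1\}^M$, define a new sequence of steps by using $w'$ instead of $w$ at the $j$-th success whenever $\xi_j=1$. The trials are always decided by the original chain. The pairs are exchangeable and success is symmetric, so the new steps are also independent with law $\nu$, and independent of $y_0$. Let $y_t^\xi,D_t^\xi$ be the corresponding positions and derivatives.

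We claim that for all large $T$, with probability at least $1-3\eta$,
\begin{equation}\label{e:cube}
\Big|{y_T^\xi-y_T\over D_T}-\sum_{j=1}^M\xi_ja_j\Big|\leq1\quad\mbox{and}\quad{1\over2}\leq{D_T^\xi\over D_T}\leq2\quad\mbox{for all }\xi,
\end{equation}
where the $a_j$ do not depend on $\xi$ and $2^{-C-q}\leq|a_j|\leq2^{C+1}$.

To see this, follow the two ratios in time. At a successful trial starting at time $t$, the two chains are at distance $O(M2^{-k_i})$, and $w,w'$ are almost affine at this scale with almost the same slope. So the first ratio increases by $\xi_ja_j+o(1)$, where $a_j:=(w'(y_t)-w(y_t))/(Dw(y_t)D_t)$, and the second is multiplied by $1+o(1)$. Here $o(1)$ refers to $i_0\to\infty$. Between successes and after the last one, both chains use the same maps. As in Lemma \ref{l:chart}, the logarithm of their distortion on $B(y_t,O(MD_t))$ is bounded by $O(M)$ times a tail of the series (\ref{e:sum}). This is also $o(1)$, because the time of the first trial tends to infinity with $i_0$. The claim follows.

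Now choose $\xi$ uniformly and independently. Below, $K$ denotes constants independent of $M$. By Chebyshev's inequality, with conditional probability at least $1-\eta$, the point $y_T^\xi$ lies in an arc $J$ of length $K\sqrt MD_T$ which does not depend on $\xi$. By the Littlewood-Offord inequality of Erd\H os \cite{Erd}, it lies in any given arc of length $4D_T$ with probability at most $K/\sqrt M$. By Fubini's theorem,
$$\E_\xi\big[\mathbf 1_J(y_T^\xi)\,\mu(B(y_T^\xi,2D_T))\big]\leq KM^{-1/2}\mu(2J).$$
We apply Markov's inequality and recall that $(y_T^\xi,D_T^\xi)$ has the law of $(y_T,D_T)$. For all large $T$, we obtain with probability at least $1-5\eta$
\begin{equation}\label{e:flat}
\mu(B(y_T,D_T))\leq KM^{-1/2}\mu\big(B(y_T,KM^{1/2}D_T)\big).
\end{equation}

Put $\psi(u):=-\log\mu(B(x_0^1,2^{-u}))$, $u_T:=-\log DW_T(x_T^1)$ and $\ell:=\log(KM^{1/2})$. If $M$ is large, (\ref{e:flat}) and stationarity give
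$$\psi(u_T)-\psi(u_T-\ell)\geq(1-\eta)\ell$$
with probability at least $1-5\eta$. Let $p:=\lceil(1+\eta)\ell/\chi\rceil$. By Birkhoff's theorem, with probability at least $1-\eta$ we also have $u_T-u_a\geq\ell$ for all $a\leq T-p$. The multiples $T$ of $p$ with both properties give non-overlapping intervals $[u_T-\ell,u_T]$. The function $\psi$ is non-decreasing, $\psi(u)\sim\alpha u$ and $u_T\sim\chi T$. Summing over these $T$ and using Fatou's lemma, we get
$$\alpha\chi p\geq(1-6\eta)(1-\eta)\ell.$$
Letting $M\to\infty$ and then $\eta\to0$ gives $\alpha=1$.
\hfill$\square$

\begin{corollary}\label{c:small}
If $\alpha<1$, then $\sup_tH(\Dc_k(y)|L_k)=o(k)$.
\end{corollary}
\proof
Put $Z:=\Dc_k(y)$ and $Z_0:=\Dc_{\log k}(y)$. Let $G$ be the event that $W_t$ has distortion at most 2 on $B(y,2/k)$. It has high probability, uniformly in $t$. The variable $Z$ has $2^k$ values, and $L_k$ has at most $2^k$ values given $L_0$. So $G^c$ contributes $o(k)$ to the estimates below.

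Draw $\tilde y$ according to $\mu$ conditioned on the arc $Z$, and put $\tilde L_k:=L_k(W_t,\tilde y)$. On $G$, each of $L_0$ and $\tilde L_0$ determines the other up to boundedly many choices, and the same holds for $L_k$ and $\tilde L_k$. By Proposition \ref{p:small},
$$H(L_k|L_0,Z)=H(L_k|L_0,\tilde y)\leq H(\tilde L_k|\tilde L_0,\tilde y)+o(k)=o(k).$$
On $G$, again up to boundedly many choices, $(W_t,L_k)$ determines $Z$, and $(W_t,Z_0)$ determines $L_0$. Hence
$$H(L_k|L_0)\geq H(Z|L_0,W_t,Z_0)-o(k)\geq H(Z|W_t,Z_0)-o(k)=H(Z)-o(k).$$
It remains to use $H(Z|L_k)=H(Z|L_0)+H(L_k|L_0,Z)-H(L_k|L_0)$.
\endproof

\section{Approximate and exact relations}\label{s:two}

In this section, we assume that $\alpha<1$ and prove that $h\leq h_F$. Fix $\epsilon>0$, then a large integer $n$, and put $k:=\lfloor\chi n\rfloor$. The letter $C$ denotes constants independent of $\epsilon$ and $n$. Let $N:=2Mn$ with $M\to\infty$. Let $R=R(M)$ be an integer tending to infinity so slowly that the estimates proved below for fixed $R$ remain valid.

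Cut $W_N$ into blocks of $n$ steps:
$$W_N=z_1s_1z_2s_2\cdots z_Ms_M,\qquad z:=(z_j),\quad s:=(s_j).$$
Let $y_1,\ldots,y_R$ be new independent points of law $\mu$. Let $Y$ consist of these points, of $\x_N$ and of the $g_i$ with $i\notin[1,N]$. It is independent of $(z,s)$. Define
$$L:=\big(L_{RN}(W_N,y)\big)_{y\in\{x_N^1,\ldots,x_N^d,y_1,\ldots,y_R\}},\qquad Q_t:=\big(\sigma(W_t,x_t^l),\Dc_k(x_t^l)\big)_{l\leq d},$$
and $P:=(L,Q_0,Q_n,\ldots,Q_N)$. This is a function of $(z,s,Y)$.

Draw a copy $z'$ of $z$, independently of $z$ given $(P,s,Y)$. Then $(z',s,Y)$ has the law of $(z,s,Y)$ and gives the same value of $P$. Primes will denote the objects built from this second copy.

\begin{lemma}\label{l:info}
If $n$ is large enough, then for all large $M$
$$I(s;z,z',Y)\leq5\epsilon Mn\quad\mbox{and}\quad h-h_F\leq4\epsilon+{C\over M}\sum_j\P(z_j\neq z_j').$$
\end{lemma}
\proof
Let $y$ be one of the points in the definition of $L$. We have $\sigma(W_N,y)/N\to\chi$ in $L^1$. By Lemma \ref{l:chart}, with high probability $W_N(y)$ lies within $2^{-\chi N+o(N)}$ of a point of $\x_0$. So $H(L_0(W_N,y)|\Dc_{\chi N}(\x_0))=o(N)$. Lemma \ref{l:ent} and Proposition \ref{p:small} then give $H(L|Y)\leq h_FN+o(N)$.

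Given $Q_{t-n}$, the integer $\sigma(W_t,x_t^l)$ has entropy $O(\log n)$. Since $W_t(x_t^l)=W_N(x_N^l)$, this integer and $L$ determine $L_k(W_t,x_t^l)$, unless $\sigma(W_t,x_t^l)+k>\sigma(W_N,x_N^l)+RN$. The last event has probability $O(1/R)$. By Corollary \ref{c:small}, $H(Q_t|Q_{t-n},L)\leq\epsilon n/2$. Therefore
$$H(P|Y)\leq2Mn(h_F+\epsilon).$$

If a block $u$ starts at time $t$, Lemma \ref{l:ent} gives
\begin{equation}\label{e:block}
I(u;\Dc_k(\x_t))\geq(h_F-\epsilon)n\quad\mbox{and}\quad H(\Dc_k(\x_t)|u)\leq\epsilon n.
\end{equation}
The $s_j$ are independent, so $I(s;P|Y)\geq Mn(h_F-\epsilon)$. Thus $H(P|s,Y)\leq Mn(h_F+3\epsilon)$, and
\begin{equation}\label{e:hidden}
H(z'|z,s,Y)=H(z|P,s,Y)\geq MH(W_n)-Mn(h_F+3\epsilon).
\end{equation}
The two copies have the same $\Dc_k(\x_t)$. So (\ref{e:block}) also gives $H(z_j'|z_j)\leq H(W_n)-(h_F-2\epsilon)n$. The first assertion follows, because
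$$I(s;z,z',Y)=H(z'|z,Y)-H(z'|z,s,Y).$$

By (\ref{e:hidden}), $\sum H(z_j'|z_j)\geq Mn(h-h_F-3\epsilon)$. On the other hand, when $z_j'\neq z_j$ we can code $z_j'$ by a word in the generators. With the law of large numbers in $L^1$, this gives
$$H(z_j'|z_j)\leq1+C\,\E\big[(1+|z_j'|)\mathbf 1_{z_j\neq z_j'}\big]\leq Cn\,\P(z_j\neq z_j')+\epsilon n.$$
The second assertion follows.
\endproof

The discrepancy between the two copies at time $t$ is $A_t:=W_t^{-1}\circ W_t'$. Let $A_j^-$ and $A_j^+$ be its values at the left and right ends of $s_j$. Then
\begin{equation}\label{e:rel}
A_j^-s_j=s_jA_j^+\quad\mbox{and}\quad A_{j-1}^+z_j'=z_jA_j^-.
\end{equation}
Choose an index uniformly in $\{1,\ldots,M\}$, and renumber the blocks so that it becomes 0. Let $\x'$ and $E'$ be the attracting and repelling points of the second copy at the right end of $s_0$. Let $\Jc$ consist of $\x'$ and of the Taylor series of $A_0^+$ at these points.

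\begin{lemma}\label{l:limit}
Along a sequence $M\to\infty$, all these objects converge jointly in law. The limit process is stationary in $j$, the $A_j^\pm$ are homeomorphisms satisfying {\rm(\ref{e:rel})}, and the following properties hold.
\begin{enumerate}
\item[(i)] The map $A_0^+$ is analytic outside $E'$, and $\Jc$ gives its Taylor series at $\x'$.
\item[(ii)] With probability at least $1-\epsilon$, its rotation number lies in $[-{1\over2d},{1\over2d}]$.
\item[(iii)] We have $I(s_0;A_0^-)\leq5\epsilon n$.
\item[(iv)] For every $K\geq1$, we have $I\big((s_j)_{-K<j\leq0}\,;\,\Jc,(z_j')_{-K<j\leq0}\big)\leq5\epsilon Kn$.
\end{enumerate}
\end{lemma}
\proof
Let $t$ be an end of a block of fixed index. Both $t$ and $N-t$ tend to infinity in probability. Put $V:=g_{t,N}$ and $\varphi:=(W_t-x_0^l)/DW_t(x_t^l)$. The identity $W_tA_t=W_t'$ reads
$$\varphi\circ A_t=\lambda_t^l\varphi'+b,\qquad\lambda_t^l:={DW_t'({x'}_t^l)\over DW_t(x_t^l)},\qquad b:={{x'}_0^l-x_0^l\over DW_t(x_t^l)}\cdot$$
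The copies have the same $Q_t$ and $L$. Hence $1/2\leq\lambda_t^l\leq2$, and $|b|\leq2^{1-RN}DV(x_N^l)$ tends to 0 in probability.

By Lemma \ref{l:chart}, $A_t$ is therefore asymptotic to $(\phi_t^l)^{-1}\circ(\lambda_t^l{\phi'}_t^l)$, with all derivatives, on compact subsets of ${J'}_t^l$. These $d$ analytic maps glue to a homeomorphism of $\T$, and by monotonicity the approximation is uniform on $\T$. The blocks, points and charts of each single copy have a fixed law, and the $\lambda_t^l$ are bounded. So we can extract a joint limit, and (i) holds. The uniform choice of the origin gives stationarity.

The same formula shows that, with probability at least $1-\epsilon$, the map $A_0^+$ has a modulus of continuity which depends on $\epsilon$ but not on $n$. It moves the first point of $\x'$ by at most $2^{-k}$. For large $n$, the $2d$-th iterate of the corresponding lift moves this point by less than 1. This gives (ii).

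Before the limit and the renumbering, $A_j^-$ is a function of $(z,z',s_{<j})$. The $s_j$ are independent, so the chain rule can be applied in either direction:
\begin{equation}\label{e:chain}
\sum_jI(s_j;z,z',Y,s_{<j})=\sum_jI(s_j;z,z',Y,s_{>j})=I(s;z,z',Y)\leq5\epsilon Mn.
\end{equation}
Mutual information is lower semicontinuous under convergence in law. So the first sum gives (iii). The second sum gives (iv), provided that each Taylor coefficient of $A_j^+$ is a function of $(z,z',Y,s_{>j})$, up to an error tending to 0 in probability.

We check this last point. Let $t$ be the right end of $s_j$. The maps $V,V'$ and the points $\x_t'$ are functions of $(z,z',Y,s_{>j})$. The equality of the two values of $L$ gives
$$|W_t(A_tV'y_i)-W_t(Vy_i)|\leq2^{1-RN}DW_t(Vy_i)\,DV(y_i).$$
The point $Vy_i$ has law $\mu$ and is independent of $W_t$. By Lemma \ref{l:chart}, with high probability
$$|A_t(V'y_i)-Vy_i|\leq2^{-RN}\quad\mbox{for all }i.$$
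With high probability, the points $V'y_i$ are also at mutual distances at least $2^{-CN}$, since $|V'|\leq CN$ and $\mu$ has no atom.

Fix an order $r$. The arc ${J'}_N^l$ has measure $1/d$, and $V'$ contracts its compact subsets. So the $r+1$ points $V'y_i$ nearest to ${x'}_t^l$ are at distance $o(1)$ from it. The divided difference of $A_t$ at these nodes is $D^rA_t({x'}_t^l)/r!+o(1)$. Replacing the values $A_t(V'y_i)$ by $Vy_i$ changes it by at most $(r+1)2^{rCN-RN}$, which tends to 0. The new divided difference is the required function.
\endproof

From now on, we work with the limit process.

\begin{lemma}\label{l:analytic}
The map $A_0^+$ is analytic on all of $\T$ with probability at least $1-C\epsilon$.
\end{lemma}
\proof
Suppose that $A_0^+$ is not analytic at $e\in E'$. On the universal cover, $e$ is the only point of $E'$ between two consecutive points of $\x'$. Continue the germs at these two points analytically towards each other along the real line, as far as possible. Either one continuation stops at $e$, or both pass $e$. In the second case, $e$ is an isolated zero of their difference.

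So $e$ belongs to a countable set which depends only on $\Jc$. Enumerate it measurably as $e_1(\Jc),e_2(\Jc),\ldots$ It is enough to bound, independently of $p$, the probability of the event $G$ that $e_\iota(\Jc)\in E'$ for some $\iota\leq p$. Let $\iota$ be the first such index on $G$, and put $\iota:=1$ outside $G$. For $j\leq0$, put
$$v_j:=z_{j+1}'s_{j+1}\cdots z_0's_0\,(e_\iota(\Jc)).$$
On $G$, this is a repelling point of the second copy at the right end of $s_j$.

Let $U_j^\pm$ be associated with $s_j$ by Lemma \ref{l:U}. The repelling set at the left end of $s_j$ is independent of $s_j$. So it misses $U_j^+$ with high probability as $n\to\infty$. By Lemma \ref{l:U}(i), its preimage under $s_j$ lies in $U_j^-$ with probability at least $1-\epsilon$. For $-K<j\leq0$, inequality (\ref{e:U}) gives
$$c_0n(\P(G)-\epsilon)\leq1+I(s_j;v_j)\leq1+I\big(s_j;\Jc,\iota,(z_i')_{-K<i\leq0},s_{j+1},\ldots,s_0\big).$$
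We sum over $j$ and use the chain rule and Lemma \ref{l:limit}(iv):
$$Kc_0n(\P(G)-\epsilon)\leq K+5\epsilon Kn+\log p.$$
Letting $K\to\infty$ gives the lemma.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{t:main}.}
We associate with each orientation preserving homeomorphism $A$ of $\T$ an invariant probability measure $\beta(A)$. If the set of fixed points is finite and non-empty, $\beta(A)$ is uniform on it. Otherwise, it is the limit of the empirical measures of the orbit of 0.

Let $G$ be the event that $A_0^+$ is analytic, is not the identity, and has rotation number $\varrho$ with $|\varrho|\leq1/(2d)$. On $G$, we compare the two $A_0^-$-invariant measures $\beta(A_0^-)$ and $(s_0)_*\beta(A_0^+)$. If $A_0^+$ has a fixed point, it has finitely many, and the two measures are equal. If not, both give mass $|\varrho|$ to each half-open interval between a point and its image under $A_0^-$. So they differ by at most $|\varrho|$ on every arc.

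In both cases, when $s_0(\T\setminus U^-)\subset U^+$, we obtain
\begin{equation}\label{e:two}
\beta(A_0^-)(U^+)+\beta(A_0^+)(U^-)\geq1-d|\varrho|\geq1/2.
\end{equation}

Draw a point $y^-$ according to $\beta(A_0^-)$. Draw $y^+$ according to $\beta(A_0^+)$ if $A_0^+$ is analytic, and put $y^+:=0$ otherwise. An analytic map is determined by $\Jc$. So Lemma \ref{l:limit} gives $I(s_0;y^\pm)\leq5\epsilon n+1$. By (\ref{e:U}) and (\ref{e:two}),
$${\P(G)-\epsilon\over2}\leq\P(y^-\in U^+)+\P(y^+\in U^-)\leq{10\epsilon n+4\over c_0n}\cdot$$
Together with Lemmas \ref{l:limit}(ii) and \ref{l:analytic}, this shows that $\P(A_0^+\neq{\rm id})\leq C\epsilon$.

By (\ref{e:rel}), if $A_{-1}^+=A_0^+={\rm id}$, then $z_0=z_0'$. By stationarity, $\P(z_0\neq z_0')\leq C\epsilon$. This probability is the limit of the averages in Lemma \ref{l:info}. Hence $h-h_F\leq C\epsilon$ for every $\epsilon>0$.

So $h_F=h$ whenever $\alpha<1$. Since $\alpha\leq1$ and $h_F\leq h$ in all cases, we have $h_F=\min(h,\chi)$. Lemma \ref{l:dim} gives the dimension formula. Finally, the densities $dg_*\mu/d\mu$ are invariant under the cyclic group in (F2), so the boundary $(\T,\pi_*\mu)$ has Furstenberg entropy $h_F$. By \cite{KV}, it is the Poisson boundary if and only if $h_F=h$.
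\hfill$\square$

\begin{remark}\rm
The theorem fails for $\mathscr C^\infty$ groups. Add to a Schottky group a diffeomorphism supported in a wandering interval, and take $\nu$ finitely supported. The group is a wreath product and $\dim\mu<1$. The new generator acts trivially on the limit set but changes the final lamp configuration. So the circle is not the Poisson boundary, and $\dim\mu=h_F/\chi<h/\chi$.
\end{remark}

\section{Dimension of harmonic measures}\label{s:fol}

We now apply the main theorem to foliations, using natural logarithms. Let $S$ be a closed connected Riemannian manifold. Let $\rho$ be a representation of $\pi_1(S)$ by orientation preserving analytic diffeomorphisms of $\T$, with image $\Gamma$. Let $\widehat S$ be the covering of $S$ with group $\Gamma$. The suspension $X:=\Gamma\backslash(\widehat S\times\T)$ carries a foliation $\Lc$ whose leaves cover $S$. We assume that $\Lc$ has no invariant transverse measure, i.e. that $\Gamma$ preserves no probability measure.

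A harmonic probability measure $m$ lifts, up to a constant, to $\int\mu_b\,d{\rm vol}(b)$, where $b\mapsto\mu_b$ is an equivariant harmonic family of probability measures on $\T$. By Harnack's inequality, any two $\mu_b$ are equivalent with bounded densities. Let $p(t,x,y)$ be the kernel of $e^{t\Delta}$ on the leaves. The Kaimanovich entropy is
$$h_K(m):=\int\Big(\lim_{t\to\infty}-{1\over t}\int p(t,x,y)\log p(t,x,y)\,dy\Big)dm(x).$$
Let $-\chi(m)$ be the exponential growth rate of the derivative of the holonomy along Brownian paths starting from $m$.

\begin{theorem}\label{t:fol}
The harmonic probability measure $m$ is unique, and $\chi(m)>0$. Each $\mu_b$ has local dimension $\min(1,h_K(m)/\chi(m))$ almost everywhere. In particular, if $S$ is a compact hyperbolic Riemann surface and $\rho$ is injective, this dimension is $\min(1,1/\chi(m))$.
\end{theorem}
\proof
Fix $b\in\widehat S$. We use the Lyons-Sullivan discretization \cite{LS} in its symmetric form \cite{BL,KL}. It gives a symmetric measure $\nu$ on $\Gamma$, with full support and finite first moment, and a constant $\tau>0$ with the following properties.
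\begin{enumerate}
\item[(D1)] Bounded harmonic functions on $\widehat S$ satisfy $f(b)=\sum\nu(g)f(gb)$.
\item[(D2)] There are random times $T_n\sim\tau n$ at which the Brownian motion is at bounded distance from $W_nb$.
\item[(D3)] The two processes have the same Poisson boundary, and the entropy of the walk is $\tau$ times that of the Brownian motion on $\widehat S$, see \cite{Kai92}.
\end{enumerate}
By (D1), $\mu_b$ is the stationary measure of $\nu$. So $m$ is unique. The holonomy from $b$ to $W_nb$ is $W_n^{-1}$. By (D2) and the symmetry of $\nu$, we have $\chi=\tau\chi(m)$.

By analyticity, only countably many points of $\T$ have a non-trivial stabilizer. So $m$-almost every leaf is isometric to $\widehat S$, and (D3) gives $h=\tau h_K(m)$. We can now apply Theorem \ref{t:main}. In the last case of the statement, $\widehat S$ is the Poincar\'e disc $\D$, whose Brownian entropy is 1.
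\endproof

Assume now that $S$ is a compact hyperbolic Riemann surface. Two points of $X$ are $(R,\epsilon)$-close if their leaves have uniformizations, centered at these points, which stay within $\epsilon$ on the disc of hyperbolic radius $R$. The resulting Bowen balls define the hyperbolic entropy $h(\Lc)$ and the lower local entropy $h^-(m)$ of \cite{DNS}.

\begin{corollary}
We have $h(\Lc)\geq h^-(m)\geq2+\min(h_K(m),\chi(m))$.
\end{corollary}
\proof
Let $\widetilde B_R$ be the projection to a transversal of the Bowen ball centered at a typical point $v\in\T$. By \cite[Section 4]{DNS}, $h(\Lc)\geq h^-(m)$ and
$$h^-(m)=2+\sup_{\epsilon>0}\liminf_{R\to\infty}-{1\over R}\log\mu_b(\widetilde B_R).$$
Lift two $\epsilon$-close uniformizations to $\D\times\T$. We see that every $v'\in\widetilde B_R$ satisfies $|g^{-1}v'-g^{-1}v|\leq C\epsilon$ whenever ${\rm dist}(b,gb)\leq R-C$.

We can realize $v$ as $x_0^1$. Brownian motion on $\D$ has speed 1, so ${\rm dist}(b,W_tb)\leq(\tau+o(1))t$. For small $\epsilon$, the times with $r_t>C\epsilon$ have a positive density. So we can choose such a time $t\sim R/\tau$ with ${\rm dist}(b,W_tb)\leq R-C$. By Lemma \ref{l:chart}, $\widetilde B_R$ lies in an arc centered at $v$ of radius $e^{-\chi(m)R+o(R)}$. Theorem \ref{t:fol} concludes the proof.
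\endproof

The bound is attained when $\rho$ is the uniformizing Fuchsian representation. In that case, $h_K(m)=\chi(m)=1$ and $h(\Lc)=3$.

The proof of Theorem \ref{t:main} uses that the holonomy maps are defined on the whole circle. It therefore leaves the following questions open.

\begin{problem}\rm
Does Theorem \ref{t:fol} hold for the extremal harmonic measures of every transversally analytic codimension one foliation of a compact manifold without invariant transverse measure?
\end{problem}

\begin{problem}\rm
For a generic holomorphic foliation of the complex projective plane, is the transverse dimension of the harmonic current equal to $h_K/\chi$?
\end{problem}

\begin{thebibliography}{99}\small

\bibitem{BL} Ballmann W., Ledrappier F., Discretization of positive harmonic functions on Riemannian manifolds and Martin boundary, {\it S\'emin. Congr.} {\bf 1} (1996), 77--92.

\bibitem{Bax} Baxendale P., Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms, {\it Probab. Theory Related Fields} {\bf 81} (1989), 521--554.

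\bibitem{Der} Deroin B., The Poisson boundary of a locally discrete group of diffeomorphisms of the circle, {\it Ergodic Theory Dynam. Systems} {\bf 33} (2013), 400--415.

\bibitem{DDK} Deroin B., Dupont C., Kleptsyn V., The dimension of harmonic currents on foliated complex surfaces, preprint (2025).

\bibitem{DKN} Deroin B., Kleptsyn V., Navas A., Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire, {\it Acta Math.} {\bf 199} (2007), 199--262.

\bibitem{DNS} Dinh T.-C., Nguy\^en V.-A., Sibony N., Entropy for hyperbolic Riemann surface laminations I, in {\it Frontiers in Complex Dynamics}, Princeton Univ. Press, 2014, 569--592. arXiv:1105.2307.

\bibitem{Erd} Erd\H os P., On a lemma of Littlewood and Offord, {\it Bull. Amer. Math. Soc.} {\bf 51} (1945), 898--902.

\bibitem{Fur} Furstenberg H., Noncommuting random products, {\it Trans. Amer. Math. Soc.} {\bf 108} (1963), 377--428.

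\bibitem{Ghy} Ghys \'E., Groups acting on the circle, {\it Enseign. Math.} {\bf 47} (2001), 329--407.

\bibitem{HJX} He W., Jiao Y., Xu D., Dimension theory of group actions by circle diffeomorphisms I: Stationary measures, arXiv:2610.13254.

\bibitem{Hoc} Hochman M., On self-similar sets with overlaps and inverse theorems for entropy, {\it Ann. of Math.} {\bf 180} (2014), 773--822.

\bibitem{HS} Hochman M., Solomyak B., On the dimension of Furstenberg measure for $SL_2(\R)$ random matrix products, {\it Invent. Math.} {\bf 210} (2017), 815--875.

\bibitem{Kai88} Kaimanovich V.A., Brownian motion on foliations: entropy, invariant measures, mixing, {\it Funct. Anal. Appl.} {\bf 22} (1988), 326--328.

\bibitem{Kai92} Kaimanovich V.A., Discretization of bounded harmonic functions on Riemannian manifolds and entropy, in {\it Potential Theory (Nagoya, 1990)}, de Gruyter, 1992, 213--223.

\bibitem{KV} Kaimanovich V.A., Vershik A.M., Random walks on discrete groups: boundary and entropy, {\it Ann. Probab.} {\bf 11} (1983), 457--490.

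\bibitem{KL} Karlsson A., Ledrappier F., Propri\'et\'e de Liouville et vitesse de fuite du mouvement brownien, {\it C. R. Math. Acad. Sci. Paris} {\bf 344} (2007), 685--690.

\bibitem{KK} Kittle S., Kogler C., On absolute continuity of inhomogeneous and contracting on average self-similar measures, preprint (2024).

\bibitem{Led} Ledrappier F., Une relation entre entropie, dimension et exposant pour certaines marches al\'eatoires, {\it C. R. Acad. Sci. Paris} {\bf 296} (1983), 369--372.

\bibitem{LS} Lyons T., Sullivan D., Function theory, random paths and covering spaces, {\it J. Differential Geom.} {\bf 19} (1984), 299--323.

\bibitem{Mak} Maker P., The ergodic theorem for a sequence of functions, {\it Duke Math. J.} {\bf 6} (1940), 27--30.

\bibitem{Rap} Rapaport A., Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\R$, preprint (2024).

\bibitem{Var} Varj\'u P., On the dimension of Bernoulli convolutions for all transcendental parameters, {\it Ann. of Math.} {\bf 189} (2019), 1001--1011.

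\end{thebibliography}

\end{document}
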